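\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lmm}{Lemma}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title[Contractible Manifolds with Nonnegative Ricci Curvature]{Contractible Manifolds with Nonnegative Ricci Curvature That Are Not Homeomorphic to Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in every dimension $n\geq 5$, a contractible complete Riemannian manifold with $\Ric\geq 0$ and Euclidean volume growth which is not homeomorphic to $\R^n$. Outside a compact set it is a cone over a homology sphere with binary icosahedral fundamental group. Thus the characterization of Euclidean space given by the soul theorem, which extends to Ricci curvature in dimension three, fails for Ricci curvature from dimension five on. The main step is a resolution surgery along a circle of quotient singularities, with a monodromy that cancels the homology of the resolution.
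\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(M^n,g)$ be a complete noncompact Riemannian manifold. If its sectional curvature is nonnegative, the soul theorem of Cheeger--Gromoll \cite{cg} identifies $M$ with a vector bundle over a closed manifold. In particular, if $M$ is contractible, then it is diffeomorphic to $\R^n$.

Under the weaker assumption $\Ric_g\geq 0$ there is no soul. Sha--Yang \cite{sy} found examples with infinitely generated homology, and Menguy \cite{menguy} found such examples with Euclidean volume growth. The fundamental group can also be infinitely generated, by Bru\`e--Naber--Semola \cite{bns1} and, in dimensions four and five, by Wu--Yan \cite{wy}. These examples are detected by their homotopy type, so they leave the contractible case untouched.

For contractible manifolds the known results are rigidity statements. By Schoen--Yau \cite{schoenyau} and Liu \cite{liu}, a contractible $3$-manifold with a complete metric of nonnegative Ricci curvature is diffeomorphic to $\R^3$. Bru\`e--Pigati--Semola \cite{bps} proved a version for noncollapsed $\mathrm{RCD}(0,3)$ manifolds with Euclidean volume growth. In any dimension, if $\Ric_g\geq0$ and the volume growth is almost maximal, then $M$ is contractible by Perelman \cite{perelman1} and diffeomorphic to $\R^n$ by Cheeger--Colding \cite{cc}. The problem of recognizing $\R^n$ among tame contractible manifolds by scalar or intermediate curvature conditions is studied by Chodosh--M\'aximo--Mukherjee \cite{cmm} and Sweeney \cite{sweeney1,sweeney2}. To our knowledge, the following basic question has been open in every dimension $n\geq4$.

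\begin{question}\label{q:main}
Is every contractible complete Riemannian $n$-manifold with $\Ric\geq0$ homeomorphic to $\R^n$? Is this true at least when the volume growth is Euclidean?
\end{question}

We answer both parts in the negative for all $n\geq5$. Throughout, $\Gamma<SU(2)$ is the binary icosahedral group, so that $\Sph^3/\Gamma$ is the Poincar\'e homology sphere.

\begin{thm}\label{thm:main}
For every $n\geq5$ there is a contractible complete Riemannian manifold $(M^n,g)$ with $\Ric_g\geq0$ which, outside a compact set, is isometric to the end of a metric cone over a closed manifold $\Sigma^{n-1}$ with $\pi_1(\Sigma)\cong\Gamma$. In particular, $(M,g)$ has Euclidean volume growth and $M$ is not homeomorphic to $\R^n$.

The same manifold carries a complete metric with $\Ric>0$ and Euclidean volume growth.
\end{thm}

The higher dimensional cases do not follow from the first one by taking products, since $M\times\R$ is diffeomorphic to $\R^{n+1}$ by Stallings \cite{stallings}. We obtain $M$ by attaching a cone to one half of the following sphere.

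\begin{prop}\label{prop:sphere}
For every $n\geq5$, the sphere $\Sph^n$ has a metric with $\Ric>0$ and an isometric involution with the following properties. The fixed set is a connected hypersurface $\Sigma$ with $\pi_1(\Sigma)\cong\Gamma$, the induced metric on $\Sigma$ has $\Ric>0$, and $\Sigma$ divides $\Sph^n$ into two contractible halves.
\end{prop}

The method comes from Zhou \cite{zhou}, who performed the resolution of quotient surface singularities as a surgery with $\Ric\geq0$ in order to prescribe asymptotic cones of $4$-manifolds. He concentrates curvature along a submanifold, using a power of the distance with exponent slightly below one. This allows him to switch off the twisting of the normal directions near a singular point, and then to insert a resolution at a much smaller scale. We follow this scheme along a circle of singular points, but we switch a twist \emph{on}. Three facts make this useful.

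\begin{itemize}
\item The resolution of $\C^2/\Gamma$ is diffeomorphic to the Milnor fiber $z_1^2+z_2^3+z_3^5=1$. The mapping torus of its monodromy has the homology of a circle \cite{milnor}.
\item The monodromy is an isometry of a Ricci flat metric, and at infinity it is a rotation of $\C^2/\Gamma$.
\item One can add a circle direction and make it null-homotopic, while keeping $\Ric>0$ on a space and on a hypersurface at the same time. For this we use the ansatz of Gibbons--Hawking \cite{gh}, which Bru\`e--Naber--Semola \cite{bns2} applied over $\Sph^3$ to obtain closed $4$-manifolds with $\Ric>0$.
\end{itemize}

Contractible manifolds with non-simply connected boundary go back to Newman \cite{newman}; our contribution is the metric.

\begin{rmk}
Dimension five is optimal for manifolds with a conical end. If $n=4$, the cross-section is a homology $3$-sphere with $\Ric>0$, so it is $\Sph^3$ or $\Sph^3/\Gamma$ by Hamilton \cite{hamilton}. The latter has nonzero Rokhlin invariant and bounds no smooth contractible manifold. In the former case $M$ is homeomorphic to $\R^4$ by Freedman \cite{freedman}.
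\end{rmk}

Our construction leaves the following points open.

\begin{question}
Does Question \ref{q:main} have a positive answer for $n=4$? In higher dimensions, which groups can replace $\Gamma$ in Theorem \ref{thm:main}?
\end{question}

Section \ref{sec:topology} describes two topological operations, and Section \ref{sec:prelim} lists the curvature formulas that we need. The operations are carried out with $\Ric>0$ in Sections \ref{sec:resolution} and \ref{sec:circle}. Section \ref{sec:proof} proves Proposition \ref{prop:sphere} and Theorem \ref{thm:main}. Appendix \ref{app} supplies the invariant Ricci flat metric.

\section{Circle fibrations and resolution along a circle}\label{sec:topology}

By a \emph{mirror space} we mean a closed connected smooth orbifold $Z$ with a smooth involution $\iota$ whose fixed set $\Sigma$ is a connected hypersurface, avoids the singular set, and divides $Z$ into two halves exchanged by $\iota$. We call $\Sigma$ the \emph{mirror} and write $W$ for one of the closed halves. A metric $g$ on $Z$ is \emph{admissible} if it is $\iota$-invariant and both $g$ and $g|_\Sigma$ have positive Ricci curvature.

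Our starting point is $Z_4=\Sph^4/\Gamma$, where $\Sph^4\subset\C^2\oplus\R$ and $\iota$ changes the sign of the last coordinate. The round metric is admissible. The mirror is $\Sph^3/\Gamma$, and the half $W_4$ is topologically the cone over it.

\subsection{Adding a circle}\label{subsec:circle}
Let $Z$ be a mirror space of dimension $m\geq4$ with at most isolated singular points. Near a point of $\Sigma$, choose coordinates $(y,y')\in\R^{m-2}\times\R^2$ in which $\iota$ changes the sign of $y_1$. Take $a>0$ so small that the closed ball $D$ of radius $3a$ lies in the chart. Take also a constant $c>0$, and put
\begin{equation}\label{eq:Q}
Q=\{|y|=a,\ y'=0\}\cong\Sph^{m-3},\qquad x=c\,(|y|-a,\,y')\in\R^3 .
\end{equation}
Then $(ay/|y|,x)$ identifies a neighborhood of $Q$ with $Q\times B^3$, and $\iota$ acts on the first factor only.

The map $x$ extends from a neighborhood of $Q$ to a smooth invariant map $\kappa:Z\to\R^3$ which vanishes only on $Q$ and is constant outside $D$. To see this, extend $c(|y|-a)$ to an invariant function which equals $1$ outside the ball of radius $2a$ and has no further zeros on $\{y'=0\}$. Then multiply $cy'$ by a radial cut-off function which equals $1$ on that ball and is supported inside $D$.

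Let $H(q)=(|q_1|^2-|q_2|^2,\,2q_1\bar q_2)$ be the Hopf map $\C^2\to\R^3$, and define
\[
\hat Z=\{(z,q)\in Z\times\C^2:\ \kappa(z)=H(q)\}.
\]
Over $Z\setminus Q$ this is a principal circle bundle, and it is a product outside $D$. The part over $Q\times B^3$ is $Q\times B^4$, so we may regard $Q$ also as a submanifold of $\hat Z$. The involution $(z,q)\mapsto(\iota z,q)$ makes $\hat Z$ a mirror space of dimension $m+1$. Its mirror $\hat\Sigma$ and its half $\hat W$ are the preimages of $\Sigma$ and $W$. If $Z$ is a manifold, so is $\hat Z$.

Let $W'$ be the closure of $W\setminus D$. It is homeomorphic to $W$.

\begin{lmm}\label{lem:topcircle}
We have $\pi_1(\hat\Sigma)\cong\pi_1(\Sigma)$. The half $\hat W$ is obtained from $W'\times\Sph^1$ by attaching a contractible manifold along $D^{m-1}\times\Sph^1$, where $D^{m-1}\subset\partial W'$ is a disc. In particular, $\hat W$ is contractible if $W$ is.
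\end{lmm}

\begin{proof}
The nonempty submanifold $Q\cap\Sigma$ has codimension three in $\Sigma$ and four in $\hat\Sigma$, so removing it changes neither fundamental group. What remains is a circle bundle. Its fiber is null-homotopic, because some fibers lie in a small $3$-sphere linking $Q\cap\Sigma$. The homotopy sequence gives the first assertion.

The hemisphere $Q\cap W$ is an unknotted proper disc in the half ball $D\cap W$. Hence the complement of an open tube about it deformation retracts onto the boundary of the tube, and this deformation lifts to the circle bundle. So the preimage of $D\cap W$ deformation retracts onto $(Q\cap W)\times\bar B^4$, which is contractible. It meets $W'\times\Sph^1$ in $(\partial D\cap W)\times\Sph^1$. Up to homotopy, we have thus attached a $2$-cell to $W'\times\Sph^1$ along a fiber.
\end{proof}

\subsection{Resolving a circle of singular points}\label{subsec:resolve}
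Let $P=z_1^2+z_2^3+z_3^5$, and let $\C^*$ act on $\C^3$ by
\[
\lambda\cdot z=(\lambda^{30}z_1,\lambda^{20}z_2,\lambda^{12}z_3),\qquad\text{so that}\qquad P(\lambda\cdot z)=\lambda^{60}P(z).
\]
Klein's invariants identify $\C^2/\Gamma$, with the action by scalars, equivariantly with $\{P=0\}$; see \cite{lamotke}. Put $X=\{P=1\}$, and let $\mu:X\to X$ be the action of $e^{2\pi i/60}$, that is,
\[
\mu(z)=(-z_1,\ e^{2\pi i/3}z_2,\ e^{2\pi i/5}z_3).
\]
By the theorem of Pham and Brieskorn \cite[\S9]{milnor}, $X$ is homotopy equivalent to a wedge of eight $2$-spheres, and the eigenvalues of $\mu_*$ on $H_2(X)$ are the eight primitive $30$th roots of unity. The $30$th cyclotomic polynomial takes the value $1$ at $1$. Therefore
\begin{equation}\label{eq:iso}
1-\mu_*\ \text{ is an automorphism of } H_2(X;\Z).
\end{equation}

We need coordinates on the end of $X$. Take a $U(1)$-equivariant tubular neighborhood of $\{P=0\}\cap\Sph^5$ in $\Sph^5$ and extend it by the action of $\R_+$. This gives a $\C^*$-equivariant retraction $\pi$ of a neighborhood of $\{P=0\}\setminus\{0\}$ onto $(\C^2\setminus\{0\})/\Gamma$. By the inverse function theorem and homogeneity, $(\pi,P)$ has a smooth inverse $\Phi(u,\beta)$ on a set $\{|\beta|<c_0|u|^{60}\}$, and
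\begin{equation}\label{eq:homog}
\Phi(\lambda u,\lambda^{60}\beta)=\lambda\cdot\Phi(u,\beta).
\end{equation}
Thus $\Phi(\cdot,1)$ identifies the end of $\C^2/\Gamma$ with the complement of a compact set in $X$, and in these coordinates $\mu(u)=e^{2\pi i/60}u$. We write $r=|u|$. For large $R$, let $X_R\subset X$ be the compact domain bounded by $\{r=R\}$.

For $L>0$ consider the mapping torus
\[
T_R=(X_R\times\R)\big/\big((z,s)\sim(\mu z,s+L)\big).
\]
Put $\alpha=2\pi/(60L)$. The change of coordinates
\begin{equation}\label{eq:untwist}
v=e^{-i\alpha s}u
\end{equation}
identifies $\partial T_R$ with $(\Sph^3/\Gamma)\times(\R/L\Z)$. So if a $5$-orbifold contains a tube $(B^4/\Gamma)\times(\R/L\Z)$, we can replace a smaller tube by $T_R$. We call this the \emph{twisted resolution} of the singular circle.

The orbifold $\hat Z_4$ has two such circles. Resolve one of them in this way, and resolve the other by reflection. The result $Z_5$ is a mirror space without singular points.

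\begin{lmm}\label{lem:contractible}
The half $W_5$ of $Z_5$ is contractible, and the mirror has fundamental group $\Gamma$.
\end{lmm}

\begin{proof}
The resolution does not change the mirror, so the second statement follows from Lemma \ref{lem:topcircle}. Since $X$ is simply connected, the projection $T_R\to\R/L\Z$ is an isomorphism on $\pi_1$. By \eqref{eq:iso} and the Wang sequence, it is also an isomorphism on integral homology.

The resolution turns $W_4'\times\Sph^1$ into $T_R$ with a collar attached. By Lemma \ref{lem:topcircle}, $W_5$ is homotopy equivalent to $T_R$ with a $2$-cell attached along a loop of degree one over $\R/L\Z$. This space is simply connected and acyclic, hence contractible.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

Apart from the gluing theorem at the end, this section consists of standard curvature formulas and their direct consequences; see \cite[Chapters 1 and 9]{besse}.

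\subsection{Conformal changes}
On an $n$-manifold $(N,g)$ with $n\geq3$, put
\[
\cL f=(n-2)\Hess f+(\Delta f)\,g .
\]
Then
\begin{equation}\label{eq:conformal}
\Ric_{e^{-2f}g}=\Ric_g+\cL f+(n-2)\big(df\otimes df-|df|^2g\big).
\end{equation}
If a function $\psi$ has no critical points on a compact set, then for large $K$ the identity
\begin{equation}\label{eq:exp}
\Hess e^{K\psi}=Ke^{K\psi}\big(K\,d\psi\otimes d\psi+\Hess \psi\big)
\end{equation}
shows that $j\Hess e^{K\psi}+(\Delta e^{K\psi})g>0$ on that set, for any fixed $j\geq0$. Conformal perturbations of this kind are familiar from the work of Ehrlich \cite{ehrlich}.

\subsection{Circle bundles and warped products}
Let $\omega$ be a connection form on a principal circle bundle over $(N,g)$, and let $\varphi>0$ be a function on $N$. For the metric $g+\varphi^2\omega^2$, a vertical unit vector $U$ and a horizontal vector $Y$, we have
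\begin{equation}\label{eq:bundle}
\begin{aligned}
\Ric(U,U)&=-\frac{\Delta\varphi}{\varphi}+\frac{\varphi^2}{2}|d\omega|^2,\qquad
|\Ric(U,Y)|=\frac{|\operatorname{div}(\varphi^3d\omega)(Y)|}{2\varphi^2},\\
\Ric(Y,Y)&=\Ric_g(Y,Y)-\frac{\Hess\varphi(Y,Y)}{\varphi}-\frac{\varphi^2}{2}|d\omega(Y,\cdot)|^2 .
\end{aligned}
\end{equation}
For a warped product $g+w^2g_Q$ with $\dim Q=d$, the mixed terms vanish and
\begin{equation}\label{eq:warped}
\Ric|_{TN}=\Ric_g-\frac{d}{w}\Hess w,\qquad
\Ric|_{TQ}=\Ric_{g_Q}-\big(w\Delta w+(d-1)|\nabla w|^2\big)g_Q .
\end{equation}

\subsection{Metrics of Gibbons--Hawking type}
Let $\omega$ be the Hopf connection on $\Sph^3$. It has period $2\pi$, and up to sign $d\omega$ is half the area form of the unit sphere $\Sph^2$.

\begin{prop}\label{prop:GH}
Let $\eps>0$, and let $b>0$, $V>0$ and $\chi$ be functions of $t$ with $V'=-\eps\chi/(2b^2)$. Put
\[
g_V=V\big(dt^2+b^2g_{\Sph^2}\big)+\eps^2V^{-1}\omega^2,
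\]
\[
E_1=\frac{\eps^2(1-\chi^2)}{8b^4V^2},\qquad E_2=-\frac{\eps\chi'}{4b^2V},\qquad \nu=\frac{\eps\chi}{4b^2V}.
\]
Then $\Ric_{g_V}$ and the Hessian of any function $w(t)$ are diagonal with respect to the radial, the $\Sph^2$ and the fiber directions. In this order, their eigenvalues are $V^{-1}$ times
\begin{align}
\Ric_{g_V}:&\qquad -\frac{2b''}{b}-E_2,\qquad -\frac{b''}{b}+\frac{1-b'^2}{b^2}-E_1-E_2,\qquad E_1+E_2;\label{eq:GHric}\\
\Hess w:&\qquad w''+\nu w',\qquad \Big(\frac{b'}{b}-\nu\Big)w',\qquad \nu w'.\label{eq:GHhess}
\end{align}
\end{prop}

\begin{proof}
Let $A=\eps V^{-1/2}$ and $B=V^{1/2}b$, and let a dot denote the arclength derivative $V^{-1/2}\partial_t$. By \eqref{eq:bundle}, the Ricci eigenvalues are
\[
-\frac{\ddot A}{A}-\frac{2\ddot B}{B},\qquad
-\frac{\ddot B}{B}+\frac{1-\dot B^2}{B^2}-\frac{\dot A\dot B}{AB}-\frac{A^2}{8B^4},\qquad
-\frac{\ddot A}{A}-\frac{2\dot A\dot B}{AB}+\frac{A^2}{8B^4}.
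\]
The eigenvalues of $\Hess w$ are $\ddot w$, $\dot w\dot B/B$ and $\dot w\dot A/A$. Now substitute $\dot A=\eps\nu/V$ and $\dot B=b'-\nu b$, and use
\[
\nu'+\frac{2b'}{b}\nu=2\nu^2-E_2,\qquad \frac{VA^2}{8B^4}=2\nu^2+E_1.\qedhere
\]
\end{proof}

\subsection{Gluing}
Second fundamental forms are taken with respect to the outward normal, with the sign that makes a Euclidean ball convex.

\begin{prop}[{Perelman \cite[Section 4]{perelman2}}]\label{prop:glue}
Let two Riemannian manifolds be glued by an isometry between compact boundary components. Suppose that both have $\Ric>0$ near these components, and that the sum of the second fundamental forms is positive definite. Then the metric can be smoothed in an arbitrarily small neighborhood of the seam, with $\Ric>0$ there.
\end{prop}

\section{Surgery with \texorpdfstring{$\Ric>0$}{Ric>0}: the twisted resolution}\label{sec:resolution}

The goal of this section is the following metric version of Section \ref{subsec:resolve}.

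\begin{prop}\label{prop:resolution}
Let a Riemannian $5$-orbifold with $\Ric>0$ contain a tube $(B^4/\Gamma)\times(\R/L\Z)$ with coordinates $(v,s)$. Suppose that the lifted metric equals $|dv|^2+ds^2$ at the points of the circle $\{v=0\}$. Then the twisted resolution of this circle has a metric with $\Ric>0$ which agrees with the given one outside a smaller tube.
\end{prop}

\subsection{Adding curvature along a submanifold}
Two metrics with $\Ric>0$ and the same $1$-jet along a submanifold can be joined with $\Ric>0$; see Gao--Yau \cite{gaoyau} and Wraith \cite{wraith}. We have to change the $1$-jet. Doing so at scale $\sigma$ costs curvature of order $\sigma^{-1}$, and we pay for it with a sublinear power of the distance.

\begin{lmm}\label{lem:flex}
Let $(N^n,g)$ have $\Ric>0$ and contain an open tube $Q\times B^k$, where $Q$ is closed and $k\geq3$. Let $x$ be the coordinate on $B^k$, and let $g_1$ be a second metric on the tube. Suppose that $g$ and $g_1$ both equal $g_Q+|dx|^2$ at the points of $Q\times\{0\}$. Then there is a metric $g'$ on $N$ with $\Ric>0$ such that:
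\begin{enumerate}[\rm (i)]
\item $g'=g$ outside an arbitrarily small neighborhood of $Q$;
\item $g'=e^{-2\Psi(|x|^2)}g_1$ near $Q$, where $\Psi$ is smooth near $0\in\R$ and $\Psi'(0)>0$;
\item every symmetry of $g$, $g_1$ and $|x|$ preserves $g'$.
\end{enumerate}
Suppose in addition that a submanifold $N'$ has $\Ric_{g|_{N'}}>0$ and meets the tube in $Q'\times(B^k\cap\R^{k'})$, where $Q'\subset Q$ is a closed submanifold and $k'\geq3$. Then we may also arrange that $\Ric_{g'|_{N'}}>0$.
\end{lmm}

\begin{proof}
Write $t=|x|$. Fix a cut-off function $\zeta$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We shall choose small constants $\tau$, $\eta$ and $\sigma<\tau/2$, in this order. The constants $C$ do not depend on them. Put
\[
g_\sigma=g+\zeta(t/\sigma)(g_1-g).
\]
Since $g_1-g=O(t)$, the metric $g_\sigma$ differs from $g_Q+|dx|^2$ by at most $Ct$. Its first derivatives are bounded by $C$ and its second derivatives by $C/\sigma$. Hence $\Ric_{g_\sigma}\geq-C\sigma^{-1}g_\sigma$ on $\{t\leq2\sigma\}$, and $g_\sigma=g$ elsewhere.

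Let $\rho=(t^2+\sigma^2)^{1/2}$ and $p=1-1/n$. With respect to $g_\sigma$, and uniformly in $\sigma$,
\[
\Hess\rho^p=p\rho^{p-2}\Big(|dx|^2-(2-p)\frac{t^2}{\rho^2}dt^2+O(t)\Big).
\]
Up to $O(t)$, the form in parentheses has eigenvalues at least $p-1$ and trace at least $k-2+p$. Moreover,
\begin{equation}\label{eq:exponent}
(n-2)(p-1)+(k-2+p)=k-1-\frac{n-1}{n}>1 .
\end{equation}
So we can fix $\tau$ such that, on $\{t\leq\tau\}$,
\[
\cL\rho^p\geq p\rho^{p-2}g_\sigma,\qquad |d\rho^p|^2\leq C\rho^{2p-2}\leq C\rho^{p-2}.
\]

Set $f=\eta\,\zeta(t/\tau)\rho^p$ and $g'=e^{-2f}g_\sigma$. On $\{t\geq\tau\}$, the function $f$ tends to zero in $C^2$ as $\eta\to0$, uniformly in $\sigma$. Thus $\Ric_{g'}>0$ there for small $\eta$. On $\{t\leq\tau\}$, formula \eqref{eq:conformal} gives, for small $\eta$,
\[
\Ric_{g'}\geq\Ric_{g_\sigma}+\tfrac12\eta p\rho^{p-2}g_\sigma .
\]
Fix such an $\eta$. The right side is positive for $t\geq2\sigma$. For $t\leq2\sigma$ it is at least
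\[
\big(\tfrac12\eta p(3\sigma)^{p-2}-C\sigma^{-1}\big)g_\sigma ,
\]
which is positive for small $\sigma$ because $p<1$. Properties (i)--(iii) hold with $\Psi(\xi)=\eta(\xi+\sigma^2)^{p/2}$.

The restriction of $g'$ to $N'$ is given by the same formula, with the same $p$. The left side of \eqref{eq:exponent} becomes $k'-1-(\dim N'-1)/n>1$. So the same estimates hold on $N'$, and we can choose $\tau$, $\eta$ and $\sigma$ for both manifolds at once.
\end{proof}

\subsection{Inserting the Milnor fiber}
By Proposition \ref{prop:ALE}, the manifold $X$ has a complete $\mu$-invariant Ricci flat metric $g_X$ such that
\begin{equation}\label{eq:decay}
|\nabla^j(g_X-|du|^2)|=O(r^{-3-j})\qquad\text{for all } j\geq0 .
\end{equation}
To extend the conformal factor of Lemma \ref{lem:flex} over $X$, we need a substitute for $r^2$.

\begin{lmm}\label{lem:potential}
There are a smooth $\mu$-invariant function $f$ on $X$ and a constant $c_1>0$ such that $f-r^2$ is constant outside a compact set, and
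\[
3\Hess f+(\Delta f)g_X\geq c_1g_X,\qquad \Delta f\geq c_1 .
\]
\end{lmm}

\begin{proof}
By \eqref{eq:decay}, there is an $R_0$ with $\Hess r^2\geq g_X$ for $r\geq R_0$. Let $\vartheta$ be a smooth convex function which vanishes on $(-\infty,R_0^2]$, has positive derivative on $(R_0^2,\infty)$, and has derivative $1$ near infinity. Then $f_0=\vartheta(r^2)$, extended by zero, is convex on $X$ and has positive Hessian for $r>R_0$.

The compact connected manifold with boundary $X_{R_0+1}$ carries a function without critical points. By \eqref{eq:exp}, there is a compactly supported function $f_1$ on $X$ with $3\Hess f_1+(\Delta f_1)g_X>0$ on $X_{R_0+1}$. For small $\eta>0$, the function $f_0+\eta f_1$ satisfies the first inequality with some $c_1>0$. So does its average $f$ over the finite group generated by $\mu$. The second inequality follows by taking the trace and decreasing $c_1$.
\end{proof}

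\begin{proof}[Proof of Proposition \ref{prop:resolution}]
On $B^4\times(\R/L\Z)$ consider the metric
\[
g_1=|dv+i\alpha v\,ds|^2+ds^2,\qquad \alpha=\frac{2\pi}{60L}.
\]
It is $\Gamma$-invariant and equals $|dv|^2+ds^2$ along $\{v=0\}$. By Lemma \ref{lem:flex}, we may assume that the given metric is $e^{-2\Psi(|v|^2)}g_1$ near the singular circle. In the coordinates $(u,s)$ of \eqref{eq:untwist}, it takes the form
\begin{equation}\label{eq:model}
e^{-2\Psi(|u|^2)}\big(|du|^2+ds^2\big),\qquad (u,s)\sim(e^{2\pi i/60}u,\,s+L).
\end{equation}

Let $0<\lambda\ll\tau\ll1$, and put $f_\lambda=\lambda^2f$. Since $g_X$ and $f$ are $\mu$-invariant, the metrics
\[
\bar g_\lambda=\lambda^2g_X+ds^2,\qquad g_\lambda=e^{-2\Psi(f_\lambda)}\bar g_\lambda
\]
descend to the mapping torus $T_{2\tau/\lambda}$. The metric $\bar g_\lambda$ is Ricci flat. With respect to it, Lemma \ref{lem:potential} gives
\[
\cL f_\lambda\geq c_1\bar g_\lambda,\qquad |f_\lambda|\leq C\tau^2,\qquad|df_\lambda|\leq C\tau,
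\]
where $C$ is independent of $\lambda$ and $\tau$. By \eqref{eq:conformal} and the chain rule,
\[
\Ric_{g_\lambda}\geq\big(c_1\Psi'(0)-C\tau^2\big)\bar g_\lambda .
\]
Fix $\tau$ so small that the right side is positive and that \eqref{eq:model} holds for $|u|\leq2\tau$.

Rescale the coordinate $u$ on the end of $X$ by the factor $\lambda$. By \eqref{eq:decay}, the metrics $g_\lambda$ then converge smoothly to \eqref{eq:model} on $\{\tau\leq|u|\leq2\tau\}$ as $\lambda\to0$. The limit has $\Ric>0$. For small $\lambda$, we can therefore join the two metrics on this region by a fixed cut-off function and keep $\Ric>0$. The resulting space is the twisted resolution.
\end{proof}

\section{Surgery with \texorpdfstring{$\Ric>0$}{Ric>0}: adding a circle}\label{sec:circle}

We turn to the metric version of Section \ref{subsec:circle}. The point is to control the space and its mirror simultaneously.

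\begin{prop}\label{prop:circle}
Let $Z$ be a mirror space of dimension $m\geq4$ with at most isolated singular points, and let $g$ be an admissible metric on $Z$. Then, for a suitable choice of the coordinates and constants in \eqref{eq:Q}, the space $\hat Z$ has an admissible metric. Over a neighborhood of each singular point of $Z$, this metric is a warped product $g+\varphi^2d\theta^2$ with $\varphi$ smooth and positive.
\end{prop}

The proof occupies the rest of this section.

\subsection{Preparing the base}
Choose normal coordinates at a point of $\Sigma$, so that $\iota$ is a linear reflection. Apply Lemma \ref{lem:flex} at this point, with $g_1$ the flat metric and $N'=\Sigma$. We obtain an admissible metric which near the origin is a radial multiple of the flat metric.

Take the ball $D$ inside this region. Then the sphere $Q$ in \eqref{eq:Q} inherits a round metric $g_Q$. For a suitable $c$, the metric equals $g_Q+|dx|^2$ along $Q$. Apply Lemma \ref{lem:flex} again, now along $Q$, with $g_1=g_Q+|dx|^2$ and $N'=\Sigma$. We obtain an admissible metric, still denoted by $g$, which near $Q$ has the form
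\[
e^{-2\Psi(|x|^2)}\big(|dx|^2+g_Q\big)=h+w(t)^2g_Q,\qquad h=dt^2+b(t)^2g_{\Sph^2}.
\]
Here $t$ is the radial arclength, $b$ is odd with $b'(0)=1$, and $w$ is even. Since $\Psi'(0)>0$, the metric $h$ has positive curvature at the origin and $w''(0)<0$. Hence we can fix $t_0>0$ such that, for $0\leq t\leq t_0$,
\begin{equation}\label{eq:tube}
\Ric_h>0,\qquad b'>0,\qquad w'\leq0,\qquad w''<0,\qquad w\Delta_hw+m\,w'^2<0 .
\end{equation}
The metric of $\Sigma$ has the same form, with $Q$ replaced by its equator $Q\cap\Sigma$. For $m=4$ this equator consists of two points.

\subsection{The metric near the fixed set}
Let $\chi:[0,t_0]\to[0,1]$ be smooth, with $\chi'<0$ on $(0,t_0)$. We require that $1-\chi$ vanishes to infinite order at $0$ and that $\chi$ vanishes to infinite order at $t_0$. For $\eps>0$ put
\[
G(t)=\int_t^{t_0}\frac{\chi}{2b^2},\qquad V=1+\eps G,
\]
and extend $V$ by $1$ outside the tube $\{t\leq t_0\}$. Let $g_\eps$ be the metric on $Z\setminus Q$ which equals $Vh+w^2g_Q$ in the tube and $g$ outside.

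Let $\omega$ be the pullback of the Hopf connection under $(z,q)\mapsto q/|q|$. This is an $\iota$-invariant connection form on $\hat Z\setminus Q$, and it equals $d\theta$ where $\kappa$ is constant. Define
\[
\hat g_\eps=g_\eps+\eps^2V^{-1}\omega^2 .
\]
Over the tube this is $g_V+w^2g_Q$, with $g_V$ as in Proposition \ref{prop:GH}.

\begin{lmm}\label{lem:nut}
The metric $\hat g_\eps$ extends smoothly across $Q$. For small $\eps$, it has $\Ric>0$ over $\{0<t<t_0\}$. Its Ricci curvature in the fiber direction is nonnegative on all of $\hat Z\setminus Q$, and over each compact subset of $\{0<t<t_0\}$ it is at least a positive constant times $\eps$. The same statements hold for the induced metric on $\hat\Sigma$.
\end{lmm}

\begin{proof}
The function $\chi/b^2-1/t^2$ is smooth at $t=0$. Hence $V=\eps k(t)/(2t)$, where $k$ is smooth and $k(0)=1$. With $\varrho^2=2\eps t$ we get
\[
g_V=k\,d\varrho^2+k\,\frac{b^2}{t^2}\cdot\frac{\varrho^2}{4}g_{\Sph^2}+\frac1k\,\varrho^2\omega^2 .
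\]
The coefficients $k$, $kb^2/t^2$ and $1/k$ are smooth functions of $\varrho^2$ with value $1$ at the origin. The metric $d\varrho^2+\frac14\varrho^2g_{\Sph^2}+\varrho^2\omega^2$ is the flat metric on $\C^2$, and $\varrho\,d\varrho$ and $\varrho^2\omega$ are smooth $1$-forms. So $g_V$ is smooth at the origin. These coordinates are compatible with $q$, since $\varrho^2$ is a smooth function of $|x|=|q|^2$ with positive derivative.

Since $V\geq1$ and $1-\chi$ vanishes to infinite order at $0$, we have $0\leq E_1,E_2\leq C\eps$ on $(0,t_0]$. Also $E_2>0$ on $(0,t_0)$. By \eqref{eq:GHric} and $\Ric_h>0$, it follows that $\Ric_{g_V}>0$ for $0<t<t_0$ when $\eps$ is small.

Next we claim that $0\leq\nu\leq b'/b$. Indeed,
\[
\frac{b}{b'}\,\nu\leq\frac{\chi}{4bb'G}\longrightarrow\frac12\qquad\text{as }t\to0 .
\]
So the claim holds on an interval $(0,t_1]$ independent of $\eps$. On $[t_1,t_0]$ it holds for small $\eps$, because $\nu=O(\eps)$ there. By \eqref{eq:GHhess} and \eqref{eq:tube}, we conclude that $\Hess_{g_V}w\leq0$. Furthermore,
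\[
\Delta_{g_V}w=V^{-1}\Delta_hw,\qquad |\nabla w|_{g_V}^2=V^{-1}w'^2 .
\]
Since $\Ric_{g_Q}\geq0$, formulas \eqref{eq:warped} and \eqref{eq:tube} show that $\Ric_{\hat g_\eps}>0$ for $0<t<t_0$. They also show that the Ricci curvature in the fiber direction is at least $E_2/V$. Outside the tube the fibers have constant length, so this curvature is nonnegative by \eqref{eq:bundle}.

We used only that $Q$ has dimension at most $m$ and nonnegative Ricci curvature. So the argument applies to $\hat\Sigma$ as well.
\end{proof}

\subsection{The metric away from the fixed set}
Outside the tube, $\hat g_\eps$ may have mixed Ricci terms of order $\eps$. To dominate them we need vertical Ricci curvature much larger than $\eps^2$. We obtain it by varying the length of the fibers.

\begin{lmm}\label{lem:sub}
There is a smooth $\iota$-invariant function $F$ on $Z$ which vanishes near $Q$ and satisfies $\Delta_gF>0$ and $\Delta_{g|_\Sigma}(F|_\Sigma)>0$ outside $\{t<t_0/2\}$.
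\end{lmm}

\begin{proof}
Take a Morse function on $\Sigma$, and extend it to a collar by adding the squared distance to $\Sigma$. Near each singular point, take the squared distance to that point. Extend generically over one half, and reflect. We obtain an invariant function $\psi$ with finitely many critical points.

Both $\Sigma$ and the regular part of the interior of $W$ are connected. After composing with an equivariant diffeomorphism supported in the regular part, we may therefore assume that all critical points other than the singular points lie in $\{t<t_0/2\}$. Along $\Sigma$ the gradient of $\psi$ is tangent to $\Sigma$, so the critical points of $\psi|_\Sigma$ also lie in this set. Near the singular points we have $\Delta \psi>0$. By \eqref{eq:exp}, the function $e^{K\psi}$ satisfies both inequalities for large $K$. Multiply it by a function of $t$ which vanishes near $0$ and equals $1$ for $t\geq t_0/4$.
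\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
Consider the invariant metric
\[
\hat g=g_\eps+\varphi^2\omega^2,\qquad \varphi=\eps V^{-1/2}e^{-\eps^{3/2}F}.
\]
Choose $t_2\in(0,t_0/2)$ with $F=0$ on $\{t\leq t_2\}$. On this set $\hat g=\hat g_\eps$, and Lemma \ref{lem:nut} applies.

On the compact set $Z\setminus\{t<t_2\}$, both $g_\eps-g$ and $\log(\varphi/\eps)$ are $O(\eps)$ together with all derivatives. Let $U$ and $Y$ be vertical and horizontal unit vectors. Let $\mathcal V_\eps\geq0$ denote the Ricci curvature of $\hat g_\eps$ in the fiber direction. By \eqref{eq:bundle},
\begin{align*}
\Ric_{\hat g}(U,U)&=\mathcal V_\eps+\eps^{3/2}\Delta_gF+O(\eps^2),\\
\Ric_{\hat g}(U,Y)&=O(\eps),\\
\Ric_{\hat g}(Y,Y)&=\Ric_g(Y,Y)+O(\eps).
\end{align*}
For $t_2\leq t\leq t_0/2$, the term $\mathcal V_\eps$ is at least a positive constant times $\eps$. On the rest of the compact set, $\Delta_gF$ has a positive lower bound. So there is a $c_2>0$ such that, for small $\eps$,
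\[
\Ric_{\hat g}(U,U)\geq c_2\eps^{3/2},\qquad \Ric_{\hat g}(Y,Y)\geq c_2 .
\]
The square of the mixed term is $O(\eps^2)$, so $\Ric_{\hat g}$ is positive definite for small $\eps$. The same computation, with $g|_\Sigma$ in place of $g$, applies to $\hat\Sigma$.

Fix such an $\eps$. Then $\hat Z$ and $\hat\Sigma$ have $\Ric>0$ away from $Q$, and $\Ric\geq0$ along $Q$ by continuity. Let $f$ be an invariant function which is supported near $Q$ and equals the squared distance to $Q$ on a smaller neighborhood. Near $Q$ we have $\cL f>0$, both on $\hat Z$ and for the restriction to $\hat\Sigma$. By \eqref{eq:conformal} and compactness, $e^{-2\eta f}\hat g$ is admissible for small $\eta>0$.

Near the singular points of $Z$ the base metric has not been changed, $f=0$ and $\omega=d\theta$. This gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first assemble the closed manifolds.

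\begin{proof}[Proof of Proposition \ref{prop:sphere}]
Apply Proposition \ref{prop:circle} to the round orbifold $Z_4=\Sph^4/\Gamma$. Near a singular circle of $\hat Z_4$, the resulting admissible metric is $g+\varphi^2d\theta^2$. Let $v$ be normal coordinates at the singular point, and let $s=\varphi(0)\theta$. In these coordinates the hypothesis of Proposition \ref{prop:resolution} holds. Resolve one circle by that proposition and the other by reflection. The metric near the mirror is unchanged, so $Z_5$ has an admissible metric. By Lemma \ref{lem:contractible}, its halves are contractible and its mirror has fundamental group $\Gamma$.

For $n\geq5$ define $Z_{n+1}=\hat Z_n$. By Proposition \ref{prop:circle}, Lemma \ref{lem:topcircle} and induction, every $Z_n$ is a smooth manifold with an admissible metric, a contractible half $W_n$, and a mirror with fundamental group $\Gamma$.

Finally, $Z_n$ is the double of $W_n$. It is simply connected by van Kampen's theorem, and it bounds the contractible manifold $W_n\times[0,1]$ of dimension at least six. By the $h$-cobordism theorem the latter is a disc, so $Z_n$ is diffeomorphic to $\Sph^n$.
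\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $W$ be a half of the sphere in Proposition \ref{prop:sphere}. Its boundary $\Sigma$ is totally geodesic, and the induced metric $g_\Sigma$ has $\Ric>0$. Let $\psi$ be a smooth function on $W$ which vanishes on $\Sigma$ and has outward normal derivative $1$. Multiply the metric by $e^{2\eta \psi}$, where $\eta>0$ is so small that $\Ric>0$ persists. The boundary metric is still $g_\Sigma$, and the second fundamental form becomes $\eta g_\Sigma$.

Choose $\delta>0$ with $2\delta<\eta$ and $\Ric_{g_\Sigma}>4(n-2)\delta^2g_\Sigma$. Let $A$ be a smooth concave function on $[0,\infty)$ with
\[
A(0)=1,\qquad A''(0)<0,\qquad \delta\leq A'\leq2\delta .
\]
By \eqref{eq:warped}, the metric $dr^2+A^2g_\Sigma$ on $[0,\infty)\times\Sigma$ satisfies
\[
\Ric(\partial_r,\partial_r)=-(n-1)\frac{A''}{A}\geq0,\qquad
\Ric|_{T\Sigma}=\Ric_{g_\Sigma}-\big(AA''+(n-2)A'^2\big)g_\Sigma>0 .
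\]
It has $\Ric>0$ near $r=0$, and its boundary has second fundamental form $-A'(0)g_\Sigma>-\eta g_\Sigma$. Proposition \ref{prop:glue} now gives a complete metric with $\Ric\geq0$ on
\[
M=W\cup_\Sigma\big([0,\infty)\times\Sigma\big).
\]
The volume growth is Euclidean because $A'\geq\delta$. If we choose $A'=\delta$ for $r\geq1$, then the end is isometric to the end of the cone over $(\Sigma,\delta^2g_\Sigma)$. If we instead choose $A''<0$ everywhere, then $\Ric>0$ on all of $M$.

The manifold $M$ deformation retracts onto $W$, so it is contractible. A loop which is essential in $\Sigma$ can be pushed arbitrarily far into the end, and it remains essential in $M\setminus W$. Thus $M$ is not simply connected at infinity, and so it is not homeomorphic to $\R^n$.
\end{proof}

\begin{rmk}
The proof also gives, for every $n\geq5$, a compact contractible $n$-manifold with $\Ric>0$ and strictly convex boundary which is not homeomorphic to a disc. Moreover, the product $M\times\R$ gives a complete metric on $\R^{n+1}$ with $\Ric\geq0$ and Euclidean volume growth which splits off a line, and whose other factor is not homeomorphic to $\R^n$.
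\end{rmk}

\appendix

\section{An invariant Ricci flat metric on the Milnor fiber}\label{app}

Ricci flat ALE metrics on the smooth manifold $X$ are due to Kronheimer \cite{kronheimer}. We need one which is invariant under $\mu$, with estimates in the equivariant coordinates of Section \ref{subsec:resolve}. We derive this in the usual way from the Calabi--Yau theorem for asymptotically conical manifolds, following Conlon--Hein \cite[Section 5]{ch}.

\begin{prop}\label{prop:ALE}
The manifold $X$ has a complete $\mu$-invariant Ricci flat metric which satisfies \eqref{eq:decay}.
\end{prop}

Write $C^\infty_\gamma$ for the space of tensors whose $j$th derivatives are $O(r^{\gamma-j})$ for all $j\geq0$. We use the following case of \cite[Theorem 2.1]{ch}; compare also \cite[Section 8.5]{joyce}.

\smallskip
\noindent\emph{Let $(X,\omega_0)$ be a complete K\"ahler surface whose metric and complex structure are asymptotic to those of $\C^2/\Gamma$, with errors in $C^\infty_\gamma$ for some $\gamma<0$. Then for every $f\in C^\infty_{-3}$ there is a unique $\phi\in C^\infty_{-1}$ such that $\omega_0+i\partial\bar\partial\phi>0$ and $(\omega_0+i\partial\bar\partial\phi)^2=e^f\omega_0^2$.}

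\begin{proof}[Proof of Proposition \ref{prop:ALE}]
The equation $dP\wedge\Omega=dz_1\wedge dz_2\wedge dz_3$ defines a nowhere vanishing holomorphic $2$-form $\Omega$ on the smooth part of each level set of $P$. It has weight $62-60=2$ under $\C^*$. On $\{P=0\}$ it is therefore a constant multiple of $du_1\wedge du_2$. On $X$, the form $\Omega\wedge\bar\Omega$ is $\mu$-invariant.

By \eqref{eq:homog}, scaling identifies the region $\{\lambda\leq r\leq2\lambda\}$ of $X$ with the region $\{1\leq|u|\leq2\}$ of $\{P=\lambda^{-60}\}$. The map $\Phi(u,\beta)$ is smooth at $\beta=0$. Hence the complex structure of $X$ and the form $\Omega$ differ from their flat counterparts by tensors in $C^\infty_{-60}$.

In particular, $r^2/2$ is strictly plurisubharmonic on $\{r\geq R_1\}$ for some $R_1$. The function $K+\log(1+|z|^2)$ is strictly plurisubharmonic on all of $X$. For large $K$ it exceeds $r^2/2$ near $\{r=R_1\}$, while it is smaller than $r^2/2$ near infinity. Take a regularized maximum of the two functions, and extend it over $X_{R_1}$ by the second one. This is a $\mu$-invariant potential for a K\"ahler form $\omega_0$, which differs from the flat form by a tensor in $C^\infty_{-60}$.

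For a suitable constant $c_3>0$, the function $f=\log(c_3\,\Omega\wedge\bar\Omega/\omega_0^2)$ belongs to $C^\infty_{-60}\subset C^\infty_{-3}$. It is $\mu$-invariant. Let $\phi$ be the solution given by the theorem above; by uniqueness, it is $\mu$-invariant too. The K\"ahler form $\omega_0+i\partial\bar\partial\phi$ has square $c_3\,\Omega\wedge\bar\Omega$, so its metric $g_X$ is Ricci flat. Since $i\partial\bar\partial\phi\in C^\infty_{-3}$, this metric is complete and satisfies \eqref{eq:decay}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{besse} A. L. Besse: \emph{Einstein manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem{bns1} E. Bru\`e, A. Naber, D. Semola: \emph{Fundamental groups and the Milnor conjecture}, Ann. of Math. \textbf{201} (2025), 225--289.

\bibitem{bns2} E. Bru\`e, A. Naber, D. Semola: \emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature}, arXiv:2504.09603.

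\bibitem{bps} E. Bru\`e, A. Pigati, D. Semola: \emph{Topological regularity and stability of noncollapsed spaces with Ricci curvature bounded below}, arXiv:2405.03839.

\bibitem{cc} J. Cheeger, T. H. Colding: \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem{cg} J. Cheeger, D. Gromoll: \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. \textbf{96} (1972), 413--443.

\bibitem{cmm} O. Chodosh, D. M\'aximo, A. Mukherjee: \emph{Complete Riemannian 4-manifolds with uniformly positive scalar curvature}, arXiv preprint, 2024.

\bibitem{ch} R. J. Conlon, H.-J. Hein: \emph{Asymptotically conical Calabi--Yau manifolds, I}, Duke Math. J. \textbf{162} (2013), 2855--2902.

\bibitem{ehrlich} P. Ehrlich: \emph{Metric deformations of curvature. I. Local convex deformations}, Geom. Dedicata \textbf{5} (1976), 1--23.

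\bibitem{freedman} M. H. Freedman: \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{gaoyau} L. Z. Gao, S.-T. Yau: \emph{The existence of negatively Ricci curved metrics on three manifolds}, Invent. Math. \textbf{85} (1986), 637--652.

\bibitem{gh} G. W. Gibbons, S. W. Hawking: \emph{Gravitational multi-instantons}, Phys. Lett. B \textbf{78} (1978), 430--432.

\bibitem{hamilton} R. S. Hamilton: \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{joyce} D. D. Joyce: \emph{Compact manifolds with special holonomy}, Oxford University Press, Oxford, 2000.

\bibitem{kronheimer} P. B. Kronheimer: \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989), 665--683.

\bibitem{lamotke} K. Lamotke: \emph{Regular solids and isolated singularities}, Vieweg, Braunschweig, 1986.

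\bibitem{liu} G. Liu: \emph{3-manifolds with nonnegative Ricci curvature}, Invent. Math. \textbf{193} (2013), 367--375.

\bibitem{menguy} X. Menguy: \emph{Noncollapsing examples with positive Ricci curvature and infinite topological type}, Geom. Funct. Anal. \textbf{10} (2000), 600--627.

\bibitem{milnor} J. Milnor: \emph{Singular points of complex hypersurfaces}, Ann. of Math. Stud. 61, Princeton University Press, Princeton, 1968.

\bibitem{newman} M. H. A. Newman: \emph{Boundaries of ULC sets in Euclidean $n$-space}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 193--196.

\bibitem{perelman1} G. Perelman: \emph{Manifolds of positive Ricci curvature with almost maximal volume}, J. Amer. Math. Soc. \textbf{7} (1994), 299--305.

\bibitem{perelman2} G. Perelman: \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison geometry, Math. Sci. Res. Inst. Publ. 30, Cambridge University Press, Cambridge, 1997, 157--163.

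\bibitem{schoenyau} R. Schoen, S.-T. Yau: \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, Princeton, 1982, 209--228.

\bibitem{sy} J.-P. Sha, D. Yang: \emph{Examples of manifolds of positive Ricci curvature}, J. Differential Geom. \textbf{29} (1989), 95--103.

\bibitem{stallings} J. Stallings: \emph{The piecewise-linear structure of Euclidean space}, Proc. Cambridge Philos. Soc. \textbf{58} (1962), 481--488.

\bibitem{sweeney1} P. Sweeney Jr.: \emph{Positive curvature conditions on contractible manifolds}, arXiv preprint, 2025.

\bibitem{sweeney2} P. Sweeney Jr.: \emph{Topology of tame contractible $n$-manifolds, $n=6,7$, with positive biRicci curvature and Ricci lower bounds}, arXiv:2610.08686.

\bibitem{wraith} D. J. Wraith: \emph{Deforming Ricci positive metrics}, Tokyo J. Math. \textbf{25} (2002), 181--189.

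\bibitem{wy} N. Wu, Z. Yan: \emph{Pr\"ufer $2$-group and Milnor's conjecture on fundamental groups}, arXiv:2608.15505.

\bibitem{zhou} S. Zhou: \emph{A family of $4$-manifolds with nonnegative Ricci curvature and prescribed asymptotic cone}, arXiv preprint, June 2024.

\end{thebibliography}

\end{document}
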